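\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\law}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tr}{\mathsf t}
\newcommand{\BH}{(\mathrm B_H)}
\newcommand{\dimH}{\dim_{\mathrm H}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\title[A dichotomy for self-similar random surfaces]{A rigidity dichotomy for the dimension of self-similar random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

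\begin{abstract}
We consider a continuous real random field on $\R^D$ with stationary increments and integrable oscillations, which is self-similar of index $H\in(0,1)$ and ergodic under scaling. We prove that either it is rigid, in the sense that two copies of it cannot differ on a ball by a non-constant Lipschitz function, or it has a local time, a graph of Hausdorff dimension $D+1-H$ and typical level sets of dimension $D-H$. No density, independence or mixing is assumed. A vector-valued version extends the dimension formulas of fractional Brownian motion over arbitrary Borel sets. The theorem applies to Takagi-Knopp series generated by general stationary tessellations, and to deterministic series in any number of variables with an integer base and a Lipschitz periodic generator. In particular it settles the two cases left open by Calka and Demichel.
\end{abstract}

\maketitle

\section*{Introduction}

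The series of Weierstrass and of Takagi-Knopp have the form
\begin{equation}\label{eq:series}
f(x)=\sum_{n=0}^\infty b^{-nH}\phi(b^nx),\qquad x\in\R^D,
\end{equation}
where $b>1$, $0<H<1$ and $\phi$ is periodic. Together with fractional Brownian motion, they are the basic models of rough surfaces. Since Mandelbrot \cite{Man}, a self-affine surface with Hurst exponent $H$ has been expected to have dimension $D+1-H$. For the box-dimension this is a matter of estimating oscillations. For the Hausdorff dimension the rule can fail \cite{McM,Urb}, and it has been established model by model, along two separate lines.

For random functions, one applies the energy method to a bound of the type
\begin{equation}\label{eq:smallball}
\P\bigl(|F(x)-F(y)|\le\varepsilon|x-y|^H\bigr)\le C\varepsilon .
\end{equation}
This covers Gaussian fields \cite{Kah}, random phases \cite{Hunt} and wavelet series whose coefficients have densities \cite{Rou}. General results on self-similar processes take a condition of this kind as a hypothesis \cite{KS,XL,SX}. Calka and Demichel \cite{CD} proved a substitute for it for sums of pyramids built on independent Poisson-Voronoi tessellations, by an explicit computation of densities. They left open the Hausdorff dimension for a randomly perturbed cubic mesh when $D\ge2$, and for the deterministic hexagonal mesh.

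For deterministic series in one variable, the approach goes back to Ledrappier \cite{Led} and relies on dynamics and entropy. With an integer base, the cosine series was treated in \cite{BBR,Shen} and the Takagi-Knopp series in \cite{BHR}. Ren and Shen \cite{RS} showed that for analytic $\phi$ the function \eqref{eq:series} is analytic or has a graph of dimension $2-H$. Liu \cite{Liu} extended this to real bases. His introduction also reports results of Iuzhakov (cosine series with real bases) and of Li, Pan, Tong and Xu (integer bases and $\phi\in C^r$, $r>1$). Self-affine interpolation surfaces and affine recursions in random environments are studied in \cite{BRS,BV,FIS,Mal}.

In this paper we give one qualitative criterion for the rule $D+1-H$, which applies to random and to deterministic models. Fix integers $D,m\ge1$, a real number $b>1$ and $H\in(0,1)$. Let $\cC$ be the space of continuous functions $f:\R^D\to\R^m$ with $f(0)=0$, and set
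\[
T_af=f(a+\cdot)-f(a),\qquad Sf=b^Hf(\cdot/b).
\]
A \emph{self-similar field} will be a random element $X$ of $\cC$ whose law $\law$ is invariant under every $T_a$, is invariant and ergodic under $S$, and satisfies
\begin{equation}\label{eq:moment}
\E\sup_{x\in[0,1]^D}|X(x)|^m<\infty .
\end{equation}
A \emph{coupling} is a pair $(X,X')$ of fields of law $\law$ defined on one probability space. We call $X$ \emph{rigid} if, for every coupling and every open ball $B$,
\[
\P\bigl(X'-X\text{ is Lipschitz and non-constant on }B\bigr)=0 .
\]
Rigidity is usually easy to rule out: one resamples a layer of a series, inserts a Lipschitz pulse, or uses a smooth Cameron-Martin shift.

When $D>Hm$, we say that a continuous function $F:\R^D\to\R^m$ has property $\BH$ if, for every closed cube $I\subset\R^D$,
\begin{enumerate}
\item[(a)] the graph of $F$ over $I$ has Hausdorff and box dimensions $D+m(1-H)$;
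\item[(b)] $F$ has a local time on $I$, that is, it maps the Lebesgue measure of $I$ to an absolutely continuous measure;
\item[(c)] for almost every $x\in I$, the level set $\{x'\in I:F(x')=F(x)\}$ has Hausdorff dimension $D-Hm$.
\end{enumerate}
Our main result is a dichotomy for real fields.

\begin{theor}\label{th:main}
Let $X$ be a self-similar field with $m=1$. Either $X$ is rigid or, almost surely, $X+u$ has property $\BH$ for every locally Lipschitz function $u$.
\end{theor}

The first alternative cannot be removed (see Section \ref{sec:rigid}). For vector-valued fields and general sets, rigidity must fail in every direction. We call $X$ \emph{flexible} if, for all unit vectors $\theta\in\R^m$ and $v\in\R^D$, there are a coupling and an open ball $B$ such that, with positive probability, $g=X'-X$ is Lipschitz on $B$ and $\theta\cdot\partial_vg$ is not almost everywhere zero on $B$. For $D=m=1$, flexible simply means not rigid.

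\begin{theor}\label{th:vector}
Let $X$ be a flexible self-similar field.
\begin{enumerate}
\item[(i)] Let $E\subset\R^D$ be a non-empty Borel set and $d=\dimH E$. Almost surely,
\begin{align*}
\dimH X(E)&=\min\{d/H,\ m\},\\
\dimH\{(x,X(x)):x\in E\}&=\min\{d/H,\ d+m(1-H)\},
\end{align*}
and $X(E)$ has positive Lebesgue measure if $d>Hm$.
\item[(ii)] If $D>Hm$ then, almost surely, $X+u$ has property $\BH$ for every locally Lipschitz function $u$.
\end{enumerate}
\end{theor}

The formulas in (i) are those of fractional Brownian motion \cite[Chapter 18]{Kah}. We now return to series. Consider a tessellation of $\R^D$ into bounded convex polytopes, each marked by an interior point called its apex. Its \emph{pyramidal function} $\Delta$ vanishes on the boundaries of the cells, equals $1$ at the apexes, and is affine on each segment joining an apex to the boundary of its cell.

\begin{theor}\label{th:series}
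Let $m=1$, $D\ge1$ and $0<H<1$.
\begin{enumerate}
\item[(i)] Let $b>1$, and let $\Delta_n$ be independent copies of the pyramidal function of a stationary marked tessellation such that the mean number of cells meeting the unit ball is finite. Then $\sum_{n\ge0}b^{-nH}\Delta_n(b^nx)$ has property $\BH$ almost surely.
\item[(ii)] Let $b\ge2$ be an integer, and let $\phi:\R^D\to\R$ be Lipschitz and periodic under a lattice of full rank. Then the function \eqref{eq:series} is Lipschitz or has property $\BH$. In particular, the graph of the hexagonal Takagi-Knopp series of \cite{CD} has Hausdorff dimension $3-H$.
\end{enumerate}
\end{theor}

Part (i) includes both the Poisson-Voronoi model and the perturbed cubic mesh of \cite{CD}, where $H$ is written $\alpha/\beta$.

The proof repeats the coupling at every scale and position. This represents the field near any point as another copy of itself plus a Lipschitz function, whose slope remains random at most scales. Such slopes create cancellation between pieces of the graph lying at the same height. We measure it in $L^p$ with $p$ close to $1$, which makes \eqref{eq:smallball} unnecessary.

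Several ideas come from earlier work. Viewing the slope of the coarse layers as a direction of projection is due to Ledrappier \cite{Led}; see also \cite{RS,Liu}. That a small set of directions can be enough for a projection theorem is the theme of \cite{Wu,OS,CSWZ}. Lemma \ref{lem:spectrum} is a weak form of the flattening phenomenon of \cite{Tsu}, Lemma \ref{lem:tomas} is the argument of Tomas \cite{Tom}, and our iteration over scales is in the spirit of \cite{PS,DJ}. The results of these papers are not used in the proofs.

In Section 1 we construct the chain of copies and prove the key estimate, Proposition \ref{prop:key}. Theorems \ref{th:main} and \ref{th:vector} are deduced from it in Section 2. Section 3 contains the proof of Theorem \ref{th:series} and a rigid example.

\section{Preliminary results}

\subsection{Notations}

We set $\Lambda=b^{1-H}>1$. The letters $\theta$ and $v$ denote unit vectors of $\R^m$ and $\R^D$, and $B_r$ is the ball of radius $r$ centered at the origin. We write $\nabla g(x)$ for the Jacobian matrix of $g$, with the value $0$ where $g$ is not differentiable. The diameter of $F(A)$ is $\osc(F,A)$, the image of a measure $\mu$ is $F_*\mu$, and $\tr_zh=h(\cdot-z)$.

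Fix a radial Schwartz function $\varphi$ on $\R^m$ whose Fourier transform equals $1$ on $B_{1/2}$ and vanishes outside $B_1$. Put $\varphi_n=2^{nm}\varphi(2^n\cdot)$ and $\psi_n=\varphi_n-\varphi_{n-1}$. The spectrum of $\psi_n$ lies in $\{2^{n-2}\le|\xi|\le2^n\}$.

We use the random dyadic grid $\cD$ made of the cubes
\[
2^U\Bigl(2^{-i}\bigl(k+[0,1)^D\bigr)+\sum_{l>i}2^{-l}e_l\Bigr),\qquad i\in\Z,\ k\in\Z^D,
\]
where $U\in[0,1)$ and $e_l\in\{0,1\}^D$ are independent and uniform. Its law is invariant under translations and dilations, and almost surely every bounded set lies in one of its cubes. We denote by $\cD(r)$ the generation whose side belongs to $(r/2,r]$, by $Q(x,r)$ the cube of $\cD(r)$ containing $x$, and by $a_Q$ the lower corner of $Q$.

Throughout this section, $\law$ is the law of a flexible self-similar field.

\subsection{A chain of copies of the field}

We first normalize the couplings. The maps $T_a$ and $S$ act on pairs coordinatewise.

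\begin{lem}\label{lem:move}
There exist $K\ge1$, a Markov kernel $\Pi$ on $\cC$ and a measure $\pi_*$ on $\cC^2$ such that:
\begin{enumerate}
\item[(i)] $\pi(df,df')=\law(df)\Pi(f,df')$ is symmetric;
\item[(ii)] for every $f$ we have $\Pi(f,\{f\})\ge1/2$, and $f'-f$ is $K$-Lipschitz on $[0,1]^D$ for $\Pi(f,\cdot)$-almost every $f'$;
\item[(iii)] $(T_y)_*\pi\ge\pi_*$ for every $y\in[0,1]^D$, and $\pi_*\{\theta\cdot\nabla(f'-f)(0)v\ne0\}>0$ for every $(\theta,v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $(\theta,v)$ with the corresponding coupling and ball $B$. This ball is a countable union of cubes $a+b^{-k}[0,1]^D$ such that $a+b^{-k}[-1,2]^D\subset B$. After applying a suitable $S^kT_a$ to both fields, we may therefore assume the following for some $K$: with positive probability, $g=X'-X$ is $K$-Lipschitz on $[-1,2]^D$ and $\theta\cdot\nabla g\,v\neq0$ on a subset of $[0,1]^D$ of positive measure. Let $\varsigma$ be the law of $(X,X')$ restricted to the event that $g$ is $K$-Lipschitz on $[-1,2]^D$, and let $\check\varsigma$ be its image under the exchange of coordinates.

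Since $\nabla g$ is bounded, the same $\varsigma$ serves for all pairs close to $(\theta,v)$. By compactness, finitely many such measures serve for all pairs. The average of the corresponding measures $(\varsigma+\check\varsigma)/4$ is symmetric, and its marginal is at most $\law/2$. Adding the missing mass on the diagonal gives a symmetric probability $\pi_0$ with marginals $\law$. We set
\[
\pi=2^{-D}\int_{[-1,1]^D}(T_a)_*\pi_0\,da,\qquad \pi_*=2^{-D}\int_{[0,1]^D}(T_a)_*\pi_0\,da .
\]
These measures satisfy (iii), because $y+[-1,1]^D\supset[0,1]^D$. It remains to disintegrate $\pi$, and to put $\Pi(f,\cdot)=\delta_f$ on the null set where (ii) fails.
\end{proof}

For $j\in\Z$ and $Q\in\cD(b^{-j})$, let $\Pi_{j,Q}$ be the kernel which applies $S^jT_{a_Q}$, then $\Pi$, then $(S^jT_{a_Q})^{-1}$. It is reversible with respect to $\law$, and its increments are $K\Lambda^j$-Lipschitz on $Q$.

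The pairs $(j,Q)$ form a tree, in which the parent of $(j,Q)$ is the pair $(j-1,\widehat Q)$ with $\widehat Q\supset Q$. Given $\cD$, we attach a field of law $\law$ to each vertex, so that the field at $(j,Q)$ is drawn from the field at its parent by $\Pi_{j,Q}$, independently along different edges. This Markov chain exists by Kolmogorov's theorem, since finitely many vertices have a common ancestor and the kernels preserve $\law$. Let $X_j^x$ be the field at the vertex $(j,Q(x,b^{-j}))$.

As $j\to-\infty$, the cubes $Q(x,b^{-j})$ exhaust $\R^D$ and the constants $K\Lambda^j$ are summable. So $X_j^x$ converges locally uniformly to a field $X$, which does not depend on $x$, has law $\law$ and is independent of $\cD$. We work with this realization of the field. With $K_1=K/(1-\Lambda^{-1})$,
\begin{equation}\label{eq:lip}
G_j^x:=X-X_j^x\ \text{ and }\ X_i^x-X_j^x\ (i<j)\ \text{ are $K_1\Lambda^j$-Lipschitz on }Q(x,b^{-j}).
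\end{equation}
We shall use three further properties of the construction.

\smallskip\noindent\emph{Markov property.} Given $(\cD,X_j^x)$, the sequence $X_j^x,X_{j-1}^x,\dots$ is a Markov chain. By reversibility its step of index $i$, from $X^x_i$ to $X^x_{i-1}$, has kernel $\Pi_{i,Q(x,b^{-i})}$. It is conditionally independent of the fields at the descendants of $(j,Q(x,b^{-j}))$. We write $\P_j^x$, $\E_j^x$ and $\Var_j^x$ for the probability, expectation and variance defined by these kernels.

\smallskip\noindent\emph{Stationarity.} The law of $\bigl(b^l(\cD-x),(S^lT_xX^x_{j+l})_{j\in\Z}\bigr)$ does not depend on $x\in\R^D$ or $l\in\Z$. This follows from the invariance of $\cD$ and from $T_aS^l=S^lT_{b^{-l}a}$.

\smallskip\noindent\emph{Slopes.} A fixed point $x$ is uniformly distributed in each of its cubes. By Rademacher's theorem, all the increments $X^x_{i-1}-X^x_i$ are almost surely differentiable at $x$. Hence so is $G_j^x$, and
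\[
Z_j^x:=\nabla G_j^x(x)=\sum_{i\le j}\nabla(X^x_{i-1}-X^x_i)(x),\qquad |Z_j^x|\le K_1\Lambda^j .
\]
We drop the superscript $x$ when $x=0$.

\subsection{Distribution of the slopes}

\begin{lem}\label{lem:variance}
The variables $V_j=\Lambda^{-2j}\min_{\theta,v}\Var_j(\theta\cdot Z_jv)$ are identically distributed and almost surely positive.
\end{lem}

\begin{proof}
By stationarity we may take $j=0$. By Lemma \ref{lem:move}(iii) and compactness, there are $c>0$ and finitely many sets $A\subset\cC^2$ with $\pi_*(A)>0$ such that, for each $(\theta,v)$, the inequality $|\theta\cdot\nabla(f'-f)(0)v|\ge c$ holds throughout one of them. Write $\pi_*=\law(df)\Pi_*(f,df')$. For each of these sets $A$, the set
\[
A^\circ=\bigl\{f:\Pi_*(f,\{f':(f,f')\in A\})>0\bigr\}
\]
has positive $\law$-measure. By ergodicity, for almost every $f$ there is $i\le0$ with $S^if\in A^\circ$.

Let $Q=Q(0,b^{-i})$. Under $\law(df)\Pi_{i,Q}(df')$ the pair $(S^if,S^if')$ has law $(T_y)_*\pi\ge\pi_*$, where $y=-b^ia_Q\in[0,1]^D$. Thus, for almost every $(\cD,X_0)$ and for every $(\theta,v)$, there is $i\le0$ such that the step of index $i$, started from $X_0$, produces with positive probability an increment $g$ with $|\theta\cdot\nabla g(0)v|\ge c\Lambda^i$.

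Choose $l<i$ with $2K_1\Lambda^l<c\Lambda^i$. With positive $\P_0$-probability the chain stays put at all the steps of index in $(l,0]$, and then $|\theta\cdot Z_0v|\le K_1\Lambda^l$. With positive probability it stays put at all of them except the step of index $i$, where it makes an increment as above, and then $|\theta\cdot Z_0v|>K_1\Lambda^l$. So the variance is positive for every $(\theta,v)$. Since it is continuous in $(\theta,v)$, its minimum is positive.
\end{proof}

The slopes may have very singular laws. The next lemma shows that their characteristic functions are nevertheless rarely large. Fix $\tau,\eta\in(0,1)$. For an integer $N\ge1$, put $R=\Lambda^N$ and
\[
\mathcal L_j^x(\theta)=\Bigl\{w\in\R^D:\ |w|\le R,\ \bigl|\E_j^x\exp\bigl(\mathrm i\Lambda^{-j}\theta\cdot Z_j^xw\bigr)\bigr|>\tau\Bigr\}.
\]
We call a set \emph{thin} if it does not contain more than $R^\eta$ points at mutual distances greater than $1$.

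\begin{lem}\label{lem:spectrum}
The probability that $\mathcal L_0(\theta)$ is thin for every $\theta$ tends to $1$ as $N\to\infty$.
\end{lem}

\begin{proof}
Let $\varepsilon>0$, and choose $\kappa>0$ such that $\P(V_0<\kappa)\le\varepsilon^2\tau/4$. Call $l\ge0$ \emph{poor} if $\P_0(V_{-l}<\kappa)>\tau/4$. Each $l$ is poor with probability at most $\varepsilon^2$. Hence, with probability at least $1-2\varepsilon$, there are at most $\varepsilon N$ poor indices in $[0,2N)$. We fix such a value of $(\cD,X_0)$ and a vector $\theta$, and we work under $\P_0$.

Let $\mathcal F_l=\sigma(X_0,\dots,X_{-l})$. The matrix $Z_0-Z_{-l}$ is $\mathcal F_l$-measurable. Consider the martingales
\[
M_l(w)=\E_0\bigl[e^{\mathrm i\theta\cdot Z_0w}\,\big|\,\mathcal F_l\bigr].
\]
Choose an integer $h\ge1$ such that $4\Lambda^{-h}<\tau\sqrt\kappa/(2K_1\Lambda)$. Call $l$ a \emph{jump} of $w$ if $\|M_{l+h}(w)-M_l(w)\|_{L^2}>\Lambda^{-h}$. By orthogonality of martingale increments, each $w$ has at most $A=h\Lambda^{2h}$ jumps.

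Let $w,w'\in\mathcal L_0(\theta)$ with $|w-w'|>1$, and let $l=l(w,w')$ be the integer such that
\[
\Lambda^{l-1}<K_1|w-w'|\le\Lambda^l .
\]
For large $N$ it lies in $[0,2N)$. We claim that $l$ is poor, or a jump of $w$, or a jump of $w'$.

Suppose not, and put $\chi=e^{\mathrm i\theta\cdot Z_0(w-w')}$. This variable is within $\Lambda^{-h}$ of an $\mathcal F_{l+h}$-measurable one, so $|M_{l+h}(w)-\chi M_{l+h}(w')|\le2\Lambda^{-h}$. Since $l$ is not a jump,
\begin{equation}\label{eq:close}
\|M_l(w)-\chi M_l(w')\|_{L^2}\le4\Lambda^{-h}.
\end{equation}
On the other hand, given $\mathcal F_l$, the phase of $\chi$ ranges in an interval of length $2$. As $|e^{\mathrm is}-1|^2\ge s^2/2$ for $|s|\le2$, we get $\Var(\chi\,|\,\mathcal F_l)\ge V_{-l}/(2K_1^2\Lambda^2)$. Since $\E_0|M_l(w')|>\tau$ and $l$ is not poor, $\E_0[|M_l(w')|^2\mathbf 1_{V_{-l}\ge\kappa}]\ge(3\tau/4)^2\ge\tau^2/2$. Therefore
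\[
\|M_l(w)-\chi M_l(w')\|_{L^2}^2\ge\E_0\bigl[|M_l(w')|^2\Var(\chi\,|\,\mathcal F_l)\bigr]\ge\frac{\kappa\tau^2}{4K_1^2\Lambda^2}.
\]
This contradicts \eqref{eq:close} and proves the claim.

Now take points of $\mathcal L_0(\theta)$ at mutual distances greater than $1$, and sort them according to their sets of jumps in $[0,2N)$. There are at most $(2N+1)^A$ classes. Within a class, $l(w,w')$ takes at most $\varepsilon N+A$ values. A set on which it takes at most $s$ values has at most $C_0^s$ points, where $C_0=C_0(D,\Lambda)$. Indeed, cutting the set into $C_0$ pieces of diameter $\Lambda$ times smaller removes the largest value, and we may argue by induction. The total number of points is thus at most $(2N+1)^AC_0^{\varepsilon N+A}$. For every sufficiently small $\varepsilon$, this is less than $R^\eta$ when $N$ is large.
\end{proof}

This information will be used through the following inequality.

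\begin{lem}\label{lem:tomas}
Let $(\chi_a)$ be a family of at most $n_1$ random variables of modulus $1$. Suppose that for each $a$ there are at most $n_2$ indices $a'$ with $|\E\chi_a\overline{\chi_{a'}}|>2\tau$. If $q\ge2$ and $1/p+1/q=1$, then for all complex numbers $c_a$,
\[
\Bigl(\E\Bigl|\sum_ac_a\chi_a\Bigr|^p\Bigr)^{1/p}\le\bigl(n_2+n_1(2\tau)^{q/2}\bigr)^{1/q}\Bigl(\sum_a|c_a|^p\Bigr)^{1/p}.
\]
\end{lem}

\begin{proof}
The kernel $k(a,a')=|\E\chi_a\overline{\chi_{a'}}|$ is symmetric. By Young's inequality for kernels \cite[Theorem 0.3.1]{Sog}, its norm from $\ell^p$ to $\ell^q$ is at most $\max_a\|k(a,\cdot)\|_{q/2}$. Hence
\[
\E\Bigl|\sum_ac_a\chi_a\Bigr|^2\le\sum_{a,a'}k(a,a')|c_a||c_{a'}|\le\bigl(n_2+n_1(2\tau)^{q/2}\bigr)^{2/q}\|c\|_p^2 .
\]
The result follows because $p\le2$.
\end{proof}

\subsection{Size of the high frequencies of the occupation measure}

\begin{prop}\label{prop:key}
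Let $\mu$ be a compactly supported probability measure on $\R^D$ such that $\mu(x+B_r)\le Cr^t$ for all $x$ and $r$, and let $\eta\in(0,1)$. There exist conjugate exponents $p>1$ and $q\ge D+m$, an integer $n_0$, and a decreasing sequence of random Borel sets $(W_n)_{n\ge n_0}$ with the following properties. Their intersection $W$ satisfies $\E\,\mu(\R^D\setminus W)\le\eta$. For all $L\ge0$, $n\ge n_0$ and $r\in[2^{-n/H},1]$,
\begin{equation}\label{eq:key}
\E\sum_{P\in\cD(r)}\sup_u\bigl\|\psi_n*(X+u)_*(\mu|_{P\cap W_n})\bigr\|_p^p\le C_L\,2^{-n(t/H-m-\eta)(p-1)},
\end{equation}
where $u$ ranges over the maps $P\to\R^m$ with $\Lip(u)\le L2^{-n}/r$, and $C_L$ does not depend on $n$ or $r$.
\end{prop}

\begin{proof}
It suffices to prove \eqref{eq:key} with $(D+5)\eta/H$ in place of $\eta$.

\smallskip\noindent\emph{Step 1: parameters.} By Bernstein's inequality, there is $C_m$ depending only on $m$ such that $\|\tr_zh-h\|_p\le C_m\rho|z|\|h\|_p$ whenever the spectrum of $h$ lies in $B_{2\rho}$. Put
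\[
C_1=C_mK_1\sqrt D,\qquad\Theta=2^{1+D/\eta},\qquad\tau=2^{-1-2D/\eta}.
\]
Choose $\varepsilon\in(0,1)$ such that
\begin{equation}\label{eq:eps}
C_1\varepsilon\Theta^2\le1\qquad\text{and}\qquad(2+K_1)\sqrt D\,\varepsilon\le\tau .
\end{equation}
Let $R=\Lambda^N$, and define $q$ by $2^q=R^\eta$. We take $N$ so large that
\begin{equation}\label{eq:N}
q\ge D+m,\qquad 2/R\le C_1\varepsilon,\qquad(17/\varepsilon)^DR^\eta+2^D\le R^{2\eta},
\end{equation}
and that the probability in Lemma \ref{lem:spectrum} is at least $1-\eta^2/8$. Note that $(2\tau)^{q/2}=R^{-D}$ and $(2R)^{D/q}\le\Theta$.

Let $r_0\in(0,1)$. For $k\in\Z$, we call a point $x$ \emph{$k$-good} if, with $j=(k+1)N$, all the sets $\mathcal L_j^x(\theta)$ are thin and
\begin{equation}\label{eq:good}
\E_j^x\sup_{y\in Q(x,r_0b^{-j})\setminus\{x\}}\frac{|G_j^x(y)-G_j^x(x)-Z_j^x(y-x)|}{|y-x|}\le R^k .
\end{equation}
This property depends only on $x$, $\cD$ and $X_j^x$. For fixed $x$, its indicators form a stationary sequence in $k$, whose law does not depend on $x$. By \eqref{eq:lip} and dominated convergence, we can fix $r_0$ so that $x$ is $k$-good with probability at least $1-\eta^2/4$. From now on, constants denoted by $C$ may depend on all these parameters, but not on $n$ or $r$.

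\smallskip\noindent\emph{Step 2: the sets $W_n$.} For a given $n$, put
\[
\rho_k=\varepsilon2^{-n}R^{-k},\qquad\cQ_k=\cD(\rho_k).
\]
Let $k_0$ be the least $k$ such that $\rho_k\le1$. The inequality $\rho_k\le r_0b^{-(k+1)N}$ is equivalent to $b^{kNH}\le r_0b^{-N}2^n/\varepsilon$, and we let $k_1$ be the largest $k$ which satisfies it. The interval $[k_0,k_1)$ increases with $n$, and contains $0$ for $n\ge n_0$, say. With $\ell=k_1-k_0$, we have
\begin{equation}\label{eq:range}
\rho_{k_1}\le C2^{-n/H},\qquad 2^{\ell}=R^{\ell\eta/q}\le C2^{n\eta/(Hq)} .
\end{equation}

Call a cube $k$-good if its $k$-good points have positive $\mu$-measure. Let $J_n(x)$ be the set of those $k\in[k_0,k_1)$ for which $Q(x,\rho_k)$ is not $k$-good, and let
\[
W_n=\bigl\{x:\ \#\bigl(J_n(x)\cap[-l,l)\bigr)\le\eta l\text{ for every integer }l\ge1\bigr\}.
\]
As $n$ grows the cubes shrink, so $J_n(x)$ increases and $W_n$ decreases. For $\mu$-almost every $k$-good point, every cube of $\cD$ containing it is $k$-good. The maximal ergodic inequality, applied to $k\ge0$ and to $k<0$ with threshold $\eta/2$, therefore gives $\E\,\mu(\R^D\setminus W)\le\eta$.

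The set $W_n$ is a disjoint union of at most $2^\ell$ sets $\{J_n=J\}$, where $J$ is deterministic and $\#J\le\eta\ell$. We fix $n$ and one such $J$. Then $\mathbf 1_{\{J_n=J\}}=\iota_{k_0}\cdots\iota_{k_1-1}$, where $\iota_k$ is the indicator of the union of the $k$-good cubes of $\cQ_k$ if $k\notin J$, and of its complement if $k\in J$. For $k_0\le k\le k_1$ we put $\mu_k=\iota_k\cdots\iota_{k_1-1}\,\mu$.

\smallskip\noindent\emph{Step 3: passing from one generation to the next.} By a partition of unity, $\psi_n$ is a sum of at most $C$ functions $\psi$ with $\|\psi\|_p\le C2^{nm/q}$, each having its spectrum in a ball of radius $2^n/R$ whose center $\xi$ satisfies $2^{n-2}\le|\xi|\le2^n$. Fix one of them. On the space of $L^p$ functions with spectrum in this ball, the translations are isometries and
\begin{equation}\label{eq:bern}
\|\tr_z-\tr_{z'}\|\le C_m2^n|z-z'|,\qquad\|\tr_z-e^{-\mathrm i\xi\cdot z}\|\le C_m2^nR^{-1}|z| .
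\end{equation}
Let $\mathcal A$ be the separable Banach algebra of operators which they generate.

Let $Q\in\cQ_k$ with $k_0\le k\le k_1$. By the definition of $k_1$, the fields $Y_Q=X^x_{kN}$ and $Y_Q^+=X^x_{(k+1)N}$ do not depend on $x\in Q$. Define
\[
f_Q=\int_Q\tr_{Y_Q(x)}\psi\,d\mu_k(x),\qquad E_Q=\sup_A\Bigl\|\int_QA(x)\tr_{Y_Q(x)}\psi\,d\mu_k(x)\Bigr\|_p,
\]
where $A$ ranges over the maps $Q\to\mathcal A$ with $A(a_Q)=0$ and $\Lip(A)\le1/\diam Q$. For any Lipschitz map $A:Q\to\mathcal A$ we then have
\begin{equation}\label{eq:freeze}
\Bigl\|\int_QA(x)\tr_{Y_Q(x)}\psi\,d\mu_k(x)-A(a_Q)f_Q\Bigr\|_p\le\Lip(A)\diam(Q)\,E_Q .
\end{equation}

Let $k<k_1$. We write $Q'$ for the cubes of $\cQ_{k+1}$ contained in $Q$. There are at most $(2R)^D$ of them, and $Y_{Q'}=Y_Q^+$ for each one. By \eqref{eq:lip}, the function $g=Y_Q-Y_Q^+$ is $K_1R^{k+1}$-Lipschitz on $Q$. Hence $\Lip(\tr_g)\diam Q'\le C_1\varepsilon$. For $A$ as in the definition of $E_Q$, we have $\|A\|\le1$ and $\Lip(A\tr_g)\diam Q'\le2/R+C_1\varepsilon\le2C_1\varepsilon$. Applying \eqref{eq:freeze} on each $Q'$ gives
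\begin{equation}\label{eq:recE}
E_Q\le\sum_{Q'}\bigl(\|f_{Q'}\|_p+2C_1\varepsilon E_{Q'}\bigr).
\end{equation}
In the same way, $f_Q$ differs from $\iota_k(a_Q)\sum_{Q'}\tr_{g(a_{Q'})}f_{Q'}$ by at most $C_1\varepsilon\sum_{Q'}E_{Q'}$ in norm. We factor out the isometry $\tr_{g(a_Q)}$ and use the second bound in \eqref{eq:bern}, with $|g(a_{Q'})-g(a_Q)|\le K_1\sqrt D\,\varepsilon2^{-n}R$. With $\chi_{Q'}=e^{-\mathrm i\xi\cdot g(a_{Q'})}$, this yields
\begin{equation}\label{eq:recf}
\|f_Q\|_p\le\iota_k(a_Q)\Bigl\|\sum_{Q'}\chi_{Q'}f_{Q'}\Bigr\|_p+C_1\varepsilon\sum_{Q'}\bigl(\|f_{Q'}\|_p+E_{Q'}\bigr).
\end{equation}

\smallskip\noindent\emph{Step 4: cancellation.} Let $k\notin J$ and $j=(k+1)N$. We condition on the $\sigma$-algebra $\mathcal G$ generated by $\cD$, by $Y_Q^+$ and by the fields at the descendants of the vertex which carries $Y_Q^+$. Then $\iota_k(a_Q)$ and all the $f_{Q'}$ are known. If $\iota_k(a_Q)=1$, the cube $Q$ contains a $k$-good point $x$. By the Markov property, the conditional law of $g=G_j^x-G_{kN}^x$ is its law under $\P_j^x$. For $a,a'\in Q$, the bounds \eqref{eq:good}, \eqref{eq:lip} and \eqref{eq:eps} give
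\[
\E_j^x\bigl|\xi\cdot\bigl(g(a')-g(a)-Z_j^x(a'-a)\bigr)\bigr|\le2^n(2+K_1)R^k\diam Q\le\tau .
\]
The vectors $w=|\xi|R^{k+1}(a_{Q''}-a_{Q'})$, where $Q',Q''\subset Q$, have norm at most $\sqrt D\,\varepsilon R\le R$. Consequently
\[
\bigl|\E_j^x\chi_{Q'}\overline{\chi_{Q''}}\bigr|>2\tau\quad\Longrightarrow\quad w\in\mathcal L_j^x(\xi/|\xi|).
\]
For fixed $Q'$ these vectors are $\varepsilon/8$-separated, and a thin set is covered by at most $R^\eta$ unit balls. So Lemma \ref{lem:tomas} applies with $n_1=(2R)^D$ and $n_2=(17/\varepsilon)^DR^\eta$. By \eqref{eq:N} its constant is at most $R^{2\eta/q}=4$. We take $c_{Q'}=f_{Q'}(y)$ and integrate over $y\in\R^m$ to obtain
\begin{equation}\label{eq:gain}
\iota_k(a_Q)\,\E\Bigl[\Bigl\|\sum_{Q'}\chi_{Q'}f_{Q'}\Bigr\|_p^p\,\Big|\,\mathcal G\Bigr]\le4^p\sum_{Q'}\|f_{Q'}\|_p^p .
\end{equation}

\smallskip\noindent\emph{Step 5: iteration.} Put
\[
\alpha_k=\Bigl(\E\sum_{Q\in\cQ_k}\|f_Q\|_p^p\Bigr)^{1/p},\qquad\beta_k=\Bigl(\E\sum_{Q\in\cQ_k}E_Q^p\Bigr)^{1/p}.
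\]
Let $\gamma_k=4$ for $k\notin J$ and $\gamma_k=\Theta$ for $k\in J$. By H\"older's inequality, $\sum_{Q'}|c_{Q'}|\le\Theta(\sum_{Q'}|c_{Q'}|^p)^{1/p}$. Hence \eqref{eq:recE}, \eqref{eq:recf} and \eqref{eq:gain} give
\[
\alpha_k\le\gamma_k\alpha_{k+1}+C_1\varepsilon\Theta(\alpha_{k+1}+\beta_{k+1}),\qquad\beta_k\le\Theta\alpha_{k+1}+2C_1\varepsilon\Theta\beta_{k+1}.
\]
By \eqref{eq:eps}, the quantity $\omega_k=\alpha_k+\beta_k/\Theta$ satisfies $\omega_k\le(\gamma_k+2)\omega_{k+1}$. The product of all these factors is at most $6^\ell\Theta^{\eta\ell}\le2^{(D+4)\ell}$. In the last generation we bound both $\|f_Q\|_p$ and $E_Q$ by $\|\psi\|_p\,\mu(Q)$, and we use $\sum_Q\mu(Q)^p\le C\rho_{k_1}^{t(p-1)}$. We obtain
\begin{equation}\label{eq:omega}
\omega_k\le C\,2^{(D+4)\ell}\,2^{-n(t/H-m)/q},\qquad k_0\le k\le k_1 .
\end{equation}

If $r\le\rho_{k_1}$, then \eqref{eq:key} follows from \eqref{eq:range} by bounding each norm by $\|\psi_n\|_p\,\mu(P)$. Otherwise, choose $k\in[k_0,k_1]$ with $\rho_k\le r<R\rho_k$. Each $P\in\cD(r)$ is a union of at most $C$ cubes $Q\in\cQ_k$. On such a cube, $\iota_{k_0},\dots,\iota_{k-1}$ are constant and $X+u-Y_Q$ has Lipschitz constant at most $K_1R^k+L2^{-n}/r$. By \eqref{eq:bern} and \eqref{eq:freeze},
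\[
\sup_u\bigl\|\psi*(X+u)_*(\mu|_{Q\cap\{J_n=J\}})\bigr\|_p\le\|f_Q\|_p+C(1+L)E_Q .
\]
We sum over the pieces $\psi$ and the sets $J$ with Minkowski's inequality. By \eqref{eq:omega}, the $p$-th root of the left-hand side of \eqref{eq:key} is at most $C(1+L)2^{(D+5)\ell}2^{-n(t/H-m)/q}$. We conclude with \eqref{eq:range} and the identity $p/q=p-1$.
\end{proof}

\section{Proof of the main theorems}

We use the following consequence of \cite[Theorem 7.7]{Mat}, and call it the \emph{slicing inequality}. If $h:A\to\R^k$ is Lipschitz and $\dimH h^{-1}(y)\ge s>0$ for a set of $y$ of positive Lebesgue measure, then $\dimH A\ge k+s$.

\subsection{Upper bounds for the dimensions}\label{sec:upper}

These hold for every self-similar field $X$, with $\cD$ independent of $X$. By \eqref{eq:moment} and invariance, a cube $Q$ of side $r$ satisfies
\begin{equation}\label{eq:osc}
\E\osc(X,Q)^s\le Cr^{Hs},\qquad0<s\le m .
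\end{equation}
Summing expectations, we see that almost surely, for every cube $I$ and every $F=X+u$ with $u$ locally Lipschitz, there is $C<\infty$ such that
\begin{equation}\label{eq:oscsum}
\sum_{P\in\cD(2^{-l}),\ P\cap I\ne\emptyset}\bigl(\osc(F,P)+2^{-lH}\bigr)^m\le Cl^22^{l(D-Hm)},\qquad l\ge1 .
\end{equation}
So the graph of $F$ over $I$ is covered by $Cl^22^{l(D+m(1-H))}$ cubes of side $2^{-l}$, and its upper box-dimension is at most $D+m(1-H)$. Moreover, up to a constant, \eqref{eq:oscsum} bounds the integral over $y\in\R^m$ of the number of these cubes $P$ which meet $F^{-1}(y)$. If $D>Hm$, it follows that $\dimH(I\cap F^{-1}(y))\le D-Hm$ for almost every $y$.

Now let $t>\dimH E$, and cover $E$ by cubes $Q_i$ of sides $r_i\le1$ with $\sum r_i^t$ arbitrarily small. The graph of $X$ over $Q_i$ is covered by $C(1+\osc(X,Q_i)/r_i)^m$ cubes of side $r_i$, and its diameter is at most $\sqrt D\,r_i+\osc(X,Q_i)$. By \eqref{eq:osc}, the graph over $E$ has almost surely zero Hausdorff content in dimension $t+m(1-H)$, and also in dimension $t/H$ if $t\le Hm$. Since $X(E)\subset\R^m$ is a projection of the graph, this gives the upper bounds in Theorem \ref{th:vector}(i).

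\subsection{Lower bounds for a flexible field}

Let $X$ be flexible, and let $\mu$, $t$, $\eta$, $p$, $q$ and $W_n$ be as in Proposition \ref{prop:key}. Put
\[
\sigma=t/H-m-2\eta .
\]
Multiply \eqref{eq:key} by $2^{n\sigma(p-1)}$ and sum over $n$ and over the dyadic values of $r$. We find that almost surely, for every $L$, there is $C<\infty$ such that
\begin{equation}\label{eq:as}
\sum_{P\in\cD(2^{-i})}\ \sup_{\Lip(u)\le L2^{i-l}}\bigl\|\psi_l*(X+u)_*(\mu|_{P\cap W_l})\bigr\|_p^p\le C2^{-l\sigma(p-1)}
\end{equation}
for all $l\ge n_0$ and $0\le i\le l/H$. We fix an outcome for which \eqref{eq:oscsum} and \eqref{eq:as} hold. At the end of each proof below, $\eta$ tends to $0$ along a summable sequence. Almost surely, $\mu$-almost every point then belongs to all but finitely many of the corresponding sets $W$.

For $F=X+u$ and a Borel set $P$, put $\nu_{P,l}=F_*(\mu|_{P\cap W_l})$ and $\nu_P=F_*(\mu|_{P\cap W})$. The functions $\varphi_l*\nu_{P,l}$ converge to $\nu_P$ when tested against continuous functions with compact support. By telescoping, for $n\ge n_0$,
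\begin{equation}\label{eq:decomp}
\nu_P=\varphi_n*\nu_{P,n}+\sum_{l>n}\psi_l*\nu_{P,l}-\sum_{l>n}\varphi_{l-1}*(\nu_{P,l-1}-\nu_{P,l}).
\end{equation}
At a point $y$, the modulus of the last sum is at most $\lambda_y(P)$, where
\[
\lambda_y(dx)=\sum_{l>n_0}|\varphi_{l-1}(y-F(x))|\,\mathbf 1_{W_{l-1}\setminus W_l}(x)\,\mu(dx).
\]
These measures satisfy
\begin{equation}\label{eq:lambda}
\int\lambda_y(\R^D)\,dy\le\|\varphi\|_1\qquad\text{and}\qquad\lambda_y(W)=0 .
\end{equation}

\begin{lem}\label{lem:super}
Let $t>Hm$. Almost surely, the following holds for $F=X$. The measure $F_*\mu$ is absolutely continuous, so that $\mu=\int\mu_y\,dy$ with $\mu_y$ carried by $F^{-1}(y)$. For almost every $y$, the measure $\mu_y$ vanishes on the sets of dimension less than $t-Hm$.

If $\mu$ is the uniform distribution on a cube and $t=D$, the same holds simultaneously for all $F=X+u$ with $u$ locally Lipschitz.
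\end{lem}

\begin{proof}
Take $\eta$ so small that $\sigma>t-Hm$. Let $i$ be large, $r=2^{-i}$, $n=\lceil Hi\rceil$ and $P\in\cD(r)$. The first term of \eqref{eq:decomp} is bounded by $C2^{nm}\mu(P)\le Cr^{t-Hm}$. We claim that $\sum_{l>n}|\psi_l*\nu_{P,l}|=h_P+h'_P$ with non-negative functions such that, for some $c>0$,
\begin{equation}\label{eq:split}
\sum_P\|h_P\|_p^p\le Cr^{H\sigma(p-1)},\qquad\sum_P\|h'_P\|_1\le Cr^c .
\end{equation}
For $F=X$ we take $h'_P=0$ and use \eqref{eq:as}. In the second case we put the terms with $l\le i$ in $h_P$, and \eqref{eq:as} applies to them again. For $l>i$, we split $P$ into cubes $P'\in\cD(2^{-l})$. Outside a ball of radius $\osc(F,P')+2^{-lH}$, the function $\psi_l*\nu_{P',l}$ has $L^1$ norm at most $C2^{-l(1-H)}\mu(P')$. Inside these balls we use H\"older's inequality, together with \eqref{eq:oscsum} and with \eqref{eq:as} for the generation $\cD(2^{-l})$. This gives
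\[
\sum_{P'\in\cD(2^{-l})}\|\psi_l*\nu_{P',l}\|_1\le C\bigl(l^22^{l(D-Hm-\sigma)}\bigr)^{1/q}+C2^{-l(1-H)}\le C2^{-cl},
\]
and \eqref{eq:split} follows.

By \eqref{eq:decomp}, \eqref{eq:lambda} and \eqref{eq:split}, every $\nu_P$ is absolutely continuous. Thus $\mu|_W=\int\tilde\mu_y\,dy$ with $\tilde\mu_y$ carried by $W\cap F^{-1}(y)$, and for almost every $y$,
\[
\tilde\mu_y(P)\le Cr^{t-Hm}+h_P(y)+h'_P(y)+\lambda_y(P).
\]
Let $0<s<H\sigma=t-Hm-2H\eta$. Call $P$ \emph{heavy} for $y$ if $\tilde\mu_y(P)>r^s$ and $\tilde\mu_y(P)\ge4\lambda_y(P)$. When $r$ is small, a heavy cube satisfies $\tilde\mu_y(P)\le4\max(h_P(y),h'_P(y))$, and therefore
\[
\tilde\mu_y(P)\le4^pr^{-s(p-1)}h_P(y)^p+4h'_P(y).
\]
By \eqref{eq:split}, the quantity $\int\sum_{P\text{ heavy}}\tilde\mu_y(P)\,dy$ is summable in $i$. So, for almost every $y$ and $\tilde\mu_y$-almost every $x$, only finitely many of the cubes $Q(x,2^{-i})$ are heavy.

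By \eqref{eq:lambda}, for almost every $y$ the measure $\lambda_y$ is finite and singular with respect to $\tilde\mu_y$. The ratio $\lambda_y(Q(x,2^{-i}))/\tilde\mu_y(Q(x,2^{-i}))$ thus tends to $0$ for $\tilde\mu_y$-almost every $x$. Hence $\tilde\mu_y(Q(x,2^{-i}))\le2^{-is}$ for all large $i$. By the mass distribution principle, $\tilde\mu_y$ vanishes on the sets of dimension less than $s$. We let $s\to H\sigma$ and then $\eta\to0$.
\end{proof}

\begin{lem}\label{lem:sub}
If $0<t\le Hm$, then $\dimH X(\supp\mu)\ge t/H$ almost surely.
\end{lem}

\begin{proof}
Take $F=X$ and $P=\R^D$ in \eqref{eq:decomp}, and drop the index $P$. Then $\nu=h+\sum_{l>n_0}\psi_l*\nu_l$ with $h\in L^1$. By \eqref{eq:as} with $i=0$, we have $\|\psi_l*\nu_l\|_p\le C2^{-l\sigma/q}$.

Let $0<s<m+\sigma$, and note that $s<m$. Suppose that the compact set $X(\supp\mu)$ has dimension less than $s$. Cover it by finitely many balls $y_i+B_{r_i}$, with $\delta=\sum r_i^s$ arbitrarily small. Let $g=\max_ig_i$, where $g_i(y)=\min\{1,(2-|y-y_i|/r_i)_+\}$. Since $q\ge m-s$,
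\[
\|\tr_zg-g\|_q^q\le C\sum_ir_i^m\min(1,|z|/r_i)^q\le C\delta|z|^{m-s}.
\]
The function $\tilde\psi_l=\varphi_{l+1}-\varphi_{l-2}$ is even, has zero mean and satisfies $\tilde\psi_l*\psi_l=\psi_l$. The last display gives $\|\tilde\psi_l*g\|_q\le C(\delta2^{-l(m-s)})^{1/q}$, and so
\[
\mu(W)=\int g\,d\nu\le\int|h|g+C\delta^{1/q}\sum_{l>n_0}2^{-l(m+\sigma-s)/q}.
\]
The right-hand side tends to $0$ with $\delta$. Thus $\mu(W)>0$ implies that $\dimH X(\supp\mu)\ge m+\sigma=t/H-2\eta$. We let $\eta\to0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th:vector}.}
(i) Only the lower bounds remain, and we may assume $d>0$. For $0<t<d$, Frostman's lemma \cite[Theorem 8.8]{Mat} provides a measure $\mu$ as in Proposition \ref{prop:key}, with compact support in $E$. If $d\le Hm$, Lemma \ref{lem:sub} shows that the image, and hence the graph, has dimension at least $t/H$. If $d>Hm$, we take $t>Hm$. By Lemma \ref{lem:super}, $\dimH(E\cap X^{-1}(y))\ge t-Hm$ for a set of $y$ of positive measure. So $X(E)$ has positive measure, and the graph has dimension at least $m+t-Hm$ by the slicing inequality. In both cases we let $t\to d$ along a sequence.

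(ii) Apply Lemma \ref{lem:super} to the uniform distributions on the cubes $[-k,k]^D$, $k\ge1$. This gives (b) for every cube $I\subset[-k,k]^D$. For almost every $x\in I$ we have $\mu_{F(x)}(I)>0$, which gives the lower bound in (c). The upper bound follows from (b) and Section \ref{sec:upper}. Finally, (b), (c) and the slicing inequality give the lower bound in (a). \hfill$\square$

\subsection{Real fields which are not rigid}\leavevmode

\noindent\textbf{Proof of Theorem \ref{th:main}.}
Suppose that $X$ is not rigid. There are a coupling, a ball $B$ and two rational points $a,a'\in B$ such that, with positive probability, $X'-X$ is Lipschitz on $B$ and takes different values at $a$ and $a'$. Let $v=(a'-a)/|a'-a|$. The process $s\mapsto X(sv)$ is a self-similar field on $\R$, and the coupling $(T_aX,T_aX')$ shows that it is flexible. So the conclusion of Theorem \ref{th:vector}(ii) holds on a Borel set of paths of full measure. For every $z\in v^\perp$, the process $s\mapsto T_zX(sv)$ has the same law. By Fubini's theorem, almost surely it belongs to this Borel set for almost every $z$.

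Fix such an outcome, a function $F=X+u$ and a cube $I$. For almost every $z$ such that $I_z=I\cap(z+\R v)$ is non-empty, the restriction of $F$ to this segment satisfies (b) and (c). Hence the map $z+sv\mapsto(z,F(z+sv))$ sends the Lebesgue measure of $I$ to an absolutely continuous measure on $v^\perp\times\R$, carried by the Borel set
\[
\Omega=\bigl\{(z,y):\dimH(I_z\cap F^{-1}(y))\ge1-H\bigr\}.
\]
This proves (b) for $F$. It also shows that, for almost every $x\in I$, the section of $\Omega$ at height $F(x)$ has positive measure in $v^\perp$. By the slicing inequality, the level set of $F$ through $x$ has dimension at least $(D-1)+(1-H)$. A second application shows that the graph over $I$ has dimension at least $D+1-H$. The matching upper bounds were proved in Section \ref{sec:upper}. \hfill$\square$

\section{Related models}

In this section $m=1$.

\subsection{Series generated by stationary tessellations}

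We prove a statement which also allows dependent layers.

\begin{prop}\label{prop:layers}
Let $(\phi_n)_{n\in\Z}$ be a stationary ergodic sequence of random locally Lipschitz functions $\R^D\to[-1,1]$. Assume that:
\begin{enumerate}
\item[(i)] the law of $(\phi_n(\cdot+b^na))_{n\in\Z}$ does not depend on $a\in\R^D$;
\item[(ii)] $\P(\Lip(\phi_0|_{B_s})>1/s)\le Cs$ for $0<s\le1$;
\item[(iii)] $\phi_0-\phi_0(0)$ is not almost surely equal to a function of $(\phi_n)_{n\ne0}$.
\end{enumerate}
Then $F(x)=\sum_{n\ge0}b^{-nH}\phi_n(b^nx)$ has property $\BH$ almost surely.
\end{prop}

\begin{proof}
Consider the bilateral series
\[
X(x)=\sum_{n\in\Z}b^{-nH}\bigl(\phi_n(b^nx)-\phi_n(0)\bigr).
\]
Apply (ii) with $s=\Lambda^{n/2}$ and the Borel-Cantelli lemma. For all but finitely many $n<0$, the term of index $n$ is $\Lambda^{n/2}$-Lipschitz on the ball of radius $b^{-n}\Lambda^{n/2}$, and these radii tend to infinity. So the series converges and $F-X$ is locally Lipschitz.

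Taking $s=2r/a$ in (ii) gives $\P(\osc(\phi_0,B_r)>a)\le Cr/a$ for $2r\le a\le2$. Hence $\E\osc(\phi_0,B_r)\le Cr\log(2/r)$ for $r\le1$, which implies \eqref{eq:moment}. The increments of $X$ are stationary by (i), and $S$ acts as the shift of the sequence $(\phi_n)$. Thus $X$ is a self-similar field.

Let $X'$ be obtained by resampling $\phi_0$ conditionally on the other layers. Then $X'-X$ is locally Lipschitz, and by (iii) it is non-constant with positive probability. So $X$ is not rigid, and Theorem \ref{th:main} applies with $u=F-X$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th:series}(i).}
Take independent copies $\phi_n=\Delta_n$, $n\in\Z$. Condition (i) is clear. If (iii) failed, $\Delta(x)-\Delta(0)$ would be deterministic, hence equal to its mean $0$, and $\Delta$ would be constant.

For a convex body $A$ and $r\le1$, Steiner's formula gives $\vol(\partial A+B_r)\le2r\vol(A+B_1)$; here the part inside $A$ is bounded by $r$ times the surface area. By Campbell's formula \cite{SW}, the probability that $B_r$ meets the boundary of a cell is therefore at most $2r$ times the mean number of cells meeting $B_1$. If $B_{2s}$ lies within a cell, then $\Delta$ is concave on $B_{2s}$ with values in $[0,1]$, so it is $(1/s)$-Lipschitz on $B_s$. This proves (ii). \hfill$\square$

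\medskip
Proposition \ref{prop:layers} also covers nested Poisson-Voronoi tessellations. Take a Poisson process of unit intensity on $\R^D\times\R_+$. Let $\mathcal X_n$ be the set of locations of the points with mark at most $b^{nD}$, and let $\phi_n$ be the pyramidal function of the Voronoi tessellation of $b^n\mathcal X_n$, with the nuclei as apexes. The map $(x,s)\mapsto(bx,b^{-D}s)$ induces a mixing transformation of the Poisson process, so $(\phi_n)$ is stationary and ergodic. Given the other sets, $\mathcal X_0\setminus\mathcal X_{-1}$ is a non-trivial independent thinning of $\mathcal X_1\setminus\mathcal X_{-1}$. Since $\mathcal X_0$ is the set of maximum points of $\phi_0$, condition (iii) holds.

\subsection{Periodic series and the hexagonal mesh}\leavevmode

\noindent\textbf{Proof of Theorem \ref{th:series}(ii).}
Let $\mathsf L$ be the lattice of periods, and consider the compact group
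\[
\Sigma=\bigl\{\vartheta\in(\R^D/\mathsf L)^{\Z}:\vartheta_{n+1}=b\vartheta_n\text{ for all }n\bigr\}.
\]
Its Haar measure is ergodic under the shift, which is the natural extension of the multiplication by $b$ on the torus. The functions
\[
g_\vartheta(x)=\sum_{n<0}b^{-nH}\bigl(\phi(b^nx+\vartheta_n)-\phi(\vartheta_n)\bigr)
\]
are Lipschitz in $x$ and continuous in $\vartheta$. For $\vartheta$ distributed according to the Haar measure, put $X=f(\cdot+\vartheta_0)-f(\vartheta_0)+g_\vartheta$. The map $S$ shifts $\vartheta$, and $T_a$ adds $(b^na)_n$ to it. So $X$ is a self-similar field. If it is not rigid, Theorem \ref{th:main} shows that a translate of $f$, and hence $f$ itself, has property $\BH$.

Suppose that $X$ is rigid. Couple $\vartheta$ with $\vartheta+\kappa$, where $\kappa$ is independent of $\vartheta$ and uniform on the subgroup $\{\kappa_0=0\}$. The two fields differ by the Lipschitz function $g_{\vartheta+\kappa}-g_\vartheta$. It must vanish almost surely, hence for all $\vartheta$ and $\kappa$ by continuity. Taking $\vartheta=0$ and $\kappa=(b^nk)_n$ with $k\in\mathsf L$, we obtain
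\[
g_0(x+k)=g_0(x)+g_0(k).
\]
So $g_0$ is the sum of a linear and a periodic function. By definition,
\[
b^{-H}g_0(bx)-g_0(x)=\phi(x)-\phi(0).
\]
The right-hand side is bounded and $b^{1-H}\ne1$, so the linear part is zero and $g_0$ is bounded. The series \eqref{eq:series} now telescopes to $f=f(0)-g_0$, which is Lipschitz.

For the hexagonal series, $b=2$ and $\phi$ is the pyramidal function of a regular hexagonal tiling, one cell of which has its center at $0$ and a vertex at $e=(1,0)$. Since $\phi\le\phi(0)=1$ and $\phi(e)=0$, we have $f(0)-f(2^{-n}e)\ge2^{-nH}$. Thus $f$ is not Lipschitz. \hfill$\square$

\subsection{A rigid field}\label{sec:rigid}

We finish with a field for which the second alternative of Theorem \ref{th:main} fails. It is a stationary version of a self-affine function of the kind studied in \cite{Urb}.

Let $f_+:[0,1]\to[0,1]$ be the continuous function with $f_+(0)=0$ and $f_+(1)=1$ whose restrictions to the four quarters of $[0,1]$, reparametrized by $[0,1]$, are
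\[
\tfrac12f_+,\qquad\tfrac12+\tfrac12f_+,\qquad\tfrac12+\tfrac12f_-,\qquad\tfrac12+\tfrac12f_+,
\]
where $f_-(x)=f_+(1-x)$. Both functions are H\"older of exponent $1/2$. They map the Lebesgue measure to the law of a number whose binary digits are independent and equal to $1$ with probability $3/4$. This law is singular.

Let $(d_n,\epsilon_n)_{n\in\Z}$ be the stationary Markov chain in which $d_{n+1}$ is uniform on $\{0,1,2,3\}$ and independent of the past, and $\epsilon_{n+1}\in\{+,-\}$ is the type of the quarter of $f_{\epsilon_n}$ with number $d_{n+1}$. This chain is ergodic. With $U_n=\sum_{i\ge1}4^{-i}d_{n+i}$, the formulas
\[
X(x)=2^{-n}\bigl(f_{\epsilon_n}(U_n+4^nx)-f_{\epsilon_n}(U_n)\bigr),\qquad U_n+4^nx\in[0,1],
\]
are consistent and almost surely define $X$ on $\R$. For $b=4$ and $H=1/2$, the map $S$ acts as the shift of the chain. Since $U_n$ is uniform and independent of $\epsilon_n$, letting $n\to-\infty$ shows that the increments are stationary. Thus $X$ is a self-similar field whose occupation measures are singular. It has no local time, and by Theorem \ref{th:main} it is rigid.

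\begin{thebibliography}{99}

\bibitem{BBR} K. Bara\'nski, B. B\'ar\'any and J. Romanowska, On the dimension of the graph of the classical Weierstrass function, \emph{Adv. Math.} 265 (2014).

\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, Hausdorff dimension of planar self-affine sets and measures, \emph{Invent. Math.} 216 (2019).

\bibitem{BRS} B. B\'ar\'any, M. Rams and K. Simon, Dimension of the repeller for a piecewise expanding affine map, arXiv:1803.03788.

\bibitem{BV} B. B\'ar\'any and M. Verma, Hausdorff dimension of the Wedding cake type surfaces, arXiv:2510.04613.

\bibitem{CD} P. Calka and Y. Demichel, Fractal random series generated by Poisson-Voronoi tessellations, arXiv:1209.4323.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, Spread-out Furstenberg sets II: general configurations and fractal restricted projections, arXiv:2610.13682.

\bibitem{DJ} S. Dyatlov and L. Jin, Dolgopyat's method and the fractal uncertainty principle, \emph{Anal. PDE} 11 (2018).

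\bibitem{FIS} \emph{Hausdorff and box dimensions of fractal interpolation surfaces}, preprint, arXiv:2612.43985.

\bibitem{Hunt} B. R. Hunt, The Hausdorff dimension of graphs of Weierstrass functions, \emph{Proc. Amer. Math. Soc.} 126 (1998).

\bibitem{Kah} J.-P. Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge University Press, 1985.

\bibitem{KS} N. K\^ono and N.-R. Shieh, Local times and related sample path properties of certain self-similar processes, \emph{J. Math. Kyoto Univ.} 33 (1993).

\bibitem{Led} F. Ledrappier, On the dimension of some graphs, \emph{Contemp. Math.} 135 (1992).

\bibitem{Liu} P. Liu, Hausdorff dimension of graphs of Weierstrass-type functions, arXiv:2612.15169.

\bibitem{Mal} R. Ma{\l}ysz, Dimensions and projections of graphs of affine recursions in random environments, arXiv:2612.03757.

\bibitem{Man} B. Mandelbrot, \emph{Fractals: form, chance, and dimension}, Freeman, 1977.

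\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{McM} C. McMullen, The Hausdorff dimension of general Sierpi\'nski carpets, \emph{Nagoya Math. J.} 96 (1984).

\bibitem{OS} T. Orponen and P. Shmerkin, Spread-out Furstenberg sets I: the sticky case, arXiv:2610.13677.

\bibitem{PS} M. Pramanik and A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, \emph{Amer. J. Math.} 129 (2007).

\bibitem{RS} H. Ren and W. Shen, A dichotomy for the Weierstrass-type functions, \emph{Invent. Math.} 226 (2021).

\bibitem{Rou} F. Roueff, Almost sure Hausdorff dimension of graphs of random wavelet series, \emph{J. Fourier Anal. Appl.} 9 (2003).

\bibitem{SW} R. Schneider and W. Weil, \emph{Stochastic and integral geometry}, Springer, 2008.

\bibitem{Shen} W. Shen, Hausdorff dimension of the graphs of the classical Weierstrass functions, \emph{Math. Z.} 289 (2018).

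\bibitem{SX} N.-R. Shieh and Y. Xiao, Hausdorff and packing dimensions of the images of random fields, \emph{Bernoulli} 16 (2010).

\bibitem{Sog} C. D. Sogge, \emph{Fourier integrals in classical analysis}, Cambridge University Press, 1993.

\bibitem{Tom} P. A. Tomas, A restriction theorem for the Fourier transform, \emph{Bull. Amer. Math. Soc.} 81 (1975).

\bibitem{Tsu} M. Tsujii, On the Fourier transforms of self-similar measures, \emph{Dyn. Syst.} 30 (2015).

\bibitem{Urb} M. Urba\'nski, The Hausdorff dimension of the graphs of continuous self-affine functions, \emph{Proc. Amer. Math. Soc.} 108 (1990).

\bibitem{Wu} M. Wu, Projection theorems with countably many exceptions and applications to the exact overlaps conjecture, arXiv:2503.21923.

\bibitem{XL} Y. Xiao and H. Lin, Dimension properties of sample paths of self-similar processes, \emph{Acta Math. Sinica (N.S.)} 10 (1994).

\end{thebibliography}

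\end{document}
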